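\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bI}{\mathbf I}
\newcommand{\bdsf}{\boldsymbol f}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathscr L}
\newcommand{\sD}{\mathscr D}
\newcommand{\sU}{\mathscr U}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
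\newcommand{\ot}{\otimes}
\newcommand{\rmN}{\mathrm N}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}

\title[Non-vanishing of Stark--Heegner points]
{Base change and the non-vanishing of Stark--Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Darmon attached to an elliptic curve $E$ over $\Q$ and a ring class character $\psi$ of a real quadratic field $K$ a $p$-adic point $P_\psi$, and conjectured that it is non-zero when $L'(E/K,\psi,1)\neq0$. We prove the algebraic counterpart of this prediction for characters of any order greater than two: $P_\psi$ is non-zero if the $\psi$-part of the Mordell--Weil group has rank one and the $p$-primary Tate--Shafarevich group is finite. We assume that $E$ is semistable, that $p\geq5$, and that the mod $p$ Galois representation is surjective. Under the same hypotheses we prove a $p$-adic Gross--Zagier formula for the product over the Galois conjugates of $\psi$.
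\end{abstract}

\maketitle

\section{Introduction}

In \cite{HY}, extending \cite{DPV}, Hsieh and Yamana restrict a two-variable family of Hilbert--Eisenstein series to the diagonal and obtain a $p$-adic $L$-function whose derivative in the weight direction has two factors. One is the cyclotomic $p$-adic $L$-function of an elliptic curve $E$, which is never identically zero. The other is a logarithm of a Stark--Heegner point. The non-vanishing of this point is one of the central predictions of Darmon \cite[Conjecture 5.15]{Dar}. For quadratic characters it can be studied by a comparison with Heegner points (\cite{BD09}, \cite{LMH}), but for characters of higher order no such comparison is known. For these characters, Darmon--Rotger \cite{DR} and Bertolini--Seveso--Venerucci \cite{BSV} show, under auxiliary hypotheses, that if the logarithm is non-zero then a Selmer group is non-zero.

The aim of this paper is to go in the opposite direction, from the arithmetic of $E$ to the non-vanishing of the point. Let $E$ be a semistable elliptic curve over $\Q$ of conductor $N$, and let $p\geq5$ be a prime factor of $N$. We assume throughout that
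\begin{equation}\tag{Sur}
G_\Q\to\operatorname{Aut}(E[p])\text{ is surjective},
\end{equation}
which is automatic for $p\geq11$ by \cite{Maz}. Let $K$ be a real quadratic field of discriminant $D$ such that
\begin{equation}\tag{Heeg}
p\text{ is inert in $K$ and every prime factor of $N/p$ splits in $K$}.
\end{equation}
Let $\psi$ be a ring class character of $K$, in the narrow sense, of conductor $c$ prime to $2DN$, and assume $\psi^2\neq1$. It is totally even or totally odd, and we denote its sign by $\epsilon$. Let $H/K$ be the cyclic extension cut out by $\psi$, let $E(H)^\psi$ be the $\psi$-eigenspace of $E(H)\ot\Qbar$, and let $\Psi$ be the set of $\Gal(\Qbar/\Q)$-conjugates of $\psi$.

From the modular symbol of sign $\epsilon$, Darmon constructs points $P_{\mathfrak a}\in E(K_p)$ indexed by the narrow class group of the order of conductor $c$. Put
\[P_\psi=\sum_{\mathfrak a}\psi(\mathfrak a)^{-1}P_{\mathfrak a}\in E(K_p)\ot\Qbar.\]
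Let $q_E$ be the Tate period and $\cL_p(E)=\log_pq_E/\ord_pq_E$. Let $\log_q=\log_p-\cL_p(E)\ord_p$, which induces $\log_E:E(K_p)\to K_p$ through the Tate uniformization. Define
\[\lambda=\Tr_{K_p/\Q_p}\circ\log_E:E(K_p)\to\Q_p\]
and extend it linearly. A fixed embedding $\Qbar\hookrightarrow\Qbar_p$ sends $H$ into $K_p$, so $\lambda$ is also defined on $E(H)\ot\Qbar_p$. Our main result is the following.

\begin{thma}
Suppose that $\dim E(H)^\psi=1$ and that $\Sha(E/H)[p^\infty]$ is finite. Then $\lambda(P_\psi)\neq0$. In particular, the Stark--Heegner point $P_\psi$ is non-zero.
\end{thma}

Thus the Birch and Swinnerton-Dyer conjecture for the twist of $E$ by $\psi$ implies Darmon's prediction that $P_\psi\neq0$ when $L'(E/K,\psi,1)\neq0$. No restriction is placed on the size of the order of $\psi$, and no $p$-adic height is assumed to be non-zero.

The proof also relates Stark--Heegner points to the cyclotomic variable. Let $L_p(E/K,\psi,s)$ be the cyclotomic $p$-adic $L$-function of $E/K$ twisted by $\psi$, normalized by the period $(\Omega_E^\epsilon)^2$. Let $\langle\,,\,\rangle_p$ be Schneider's cyclotomic $p$-adic height pairing.

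\begin{thmb}
Keep the hypotheses of Theorem A. For each $\phi\in\Psi$ there is a unique $\mathbf P_\phi\in E(H)^\phi\ot_{\Qbar}\Qbar_p$ with $\lambda(\mathbf P_\phi)=\lambda(P_\phi)$. The functions $L_p(E/K,\phi,s)$ vanish to order at least two at $s=1$, and
\[\prod_{\phi\in\Psi}L_p''(E/K,\phi,1)=C\prod_{\phi\in\Psi}\cL_p(E)\,\langle\mathbf P_\phi,\mathbf P_{\phi^{-1}}\rangle_p\qquad\text{with }C\in\Qbar^\times.\]
\end{thmb}

\begin{Remark}\noindent
\begin{itemize}
\item Both theorems are deduced from Theorem \ref{T:main}, whose hypothesis involves only the Selmer groups of the characters in $\Psi$.
\item Let $\psi$ be odd with $c=1$. Under the hypotheses of Theorem A, the factorization \cite[(1.1)]{HY} shows that the twisted triple product $p$-adic $L$-function of Hsieh and Yamana vanishes to order exactly one along $k=2$.
\item We do not prove that $P_\psi$ is algebraic. Write $\mathbf P_\phi=c_\phi Q_\phi$ with $Q_\phi\in E(H)^\phi$. If the heights in Theorem B are non-zero, then the $p$-adic Birch and Swinnerton-Dyer formula for these twists implies that $\prod_\phi c_\phi$ is algebraic. Our method does not separate the factors in Theorem B.
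\end{itemize}
\end{Remark}

We sketch the argument. By Bertolini and Darmon, $\lambda(P_\psi)$ is the derivative at $k=2$ of a square root of a two-variable $p$-adic $L$-function $\sL(K,\psi)(k,s)$ restricted to the line $s=k/2$. We therefore need an upper bound for an order of vanishing. Such bounds come from Eisenstein congruences, and this is how Venerucci \cite{Ven} proves a $p$-converse theorem over $\Q$; see \cite{BJPV} for a version over real quadratic fields. However, Wan's divisibility for Hilbert modular forms \cite{Wan} requires a trivial central character, while the twist by $\psi$ has central character $\psi^2$.

We use instead that $\sum_{\phi\in\Psi}\phi$ is an integral combination of representations induced from trivial or quadratic characters of totally real subfields $F$ of $H$. The coefficients have both signs, so a divisibility over each $F$ is not enough. We upgrade Wan's divisibility over a CM extension $M/F$ to an equality near $(k,s)=(2,1)$, although every prime above $p$ is exceptional there (Theorem \ref{T:MC}). We then remove $M$ by means of quadratic twists of analytic rank zero, keeping only the lowest order terms of the Taylor series. Finally, the periods over different fields introduce an unknown power of $k-2$. We control it by showing that the ratio of the analytic and the algebraic $p$-adic $L$-functions is unchanged by certain quadratic twists.

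The Euler system used for the upgrade is that of Bertolini and Darmon \cite{BD05}, in the form given by Howard \cite{How}. Its versions over totally real fields (\cite{Lon}, \cite{Nek12}, \cite{Xie}) do not give the statement we need under our hypotheses, so we include a proof. It uses the patching of Sweeting \cite{Swe} and, like \cite{Nek12} and \cite{Xie}, avoids Ihara's lemma. For another use of Wan's theorem through base change, see \cite{BCS}.

The analytic $p$-adic $L$-functions are recalled in Section 2. In Section 3 we define their algebraic counterparts, compute leading terms and state Wan's theorem. Section 4 contains the Euler system argument and the equality over $M$. In Section 5 we descend to $K$, and Theorems A and B are proved in Section 6.

\section{$p$-adic $L$-functions over totally real fields}

\subsection{Notation}\label{SS:notation}
Fix an isomorphism $\C\simeq\Qbar_p$ compatible with the embeddings of $\Qbar$. Let $\bdsf$ be the Hida family through the newform attached to $E$, with coefficient ring $\bI$. It is \'etale over the weight space at this point, so the weight $k$ is a local coordinate. We write $a_p(k)$ for the $U_p$-eigenvalue and $f_k$ for the newform attached to a classical weight $k$. Put
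\[x=k-2,\qquad y=s-k/2.\]
Let $\cR$ be the ring of power series in $x,y$ that converge near the origin, over a finite extension of $\Q_p$ that we enlarge as needed. It is a regular local ring. We write $\Phi\sim\Phi'$ if $\Phi/\Phi'$ is a unit.

The \emph{leading form} of a non-zero $\Phi\in\cR$ is its homogeneous part of lowest degree. Let $[\Phi]$ be its class in the torsion-free group of non-zero homogeneous rational functions of $x,y$ modulo constants. Let $\ord_x\Phi$ be the exponent of the prime element $x$ in $\Phi$, and put
\[\nu(\Phi)=[x^{-\ord_x\Phi}\,\Phi].\]
Both $[\,\cdot\,]$ and $\nu$ extend to homomorphisms on the multiplicative group of the fraction field, and $\nu$ is trivial on units and on $x$.

\begin{defn}
A totally real field $F$ is \emph{allowable} if it is obtained from $K$ by a tower of cyclic extensions, is unramified at the primes dividing $N$, and $p\cO_K$ splits completely in $F$. We put $d=[F:\Q]$ and $e=d/2$, the number of primes above $p$.

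A pair $(F,\xi)$ is \emph{allowable} if $F$ is allowable and $\xi$ is a totally even or totally odd character of $G_F$ of finite order, unramified at the primes dividing $N$ and trivial on the decomposition groups above $p$. It is a \emph{quadratic pair} if moreover $\xi^2=1$.

A \emph{CM character} for a quadratic pair $(F,\xi)$ is a totally odd quadratic character $\chi$ of $G_F$ that is ramified at some finite prime and split at every prime dividing $2N$, the conductor of $\xi$ or the discriminant of $F$.
\end{defn}

For a quadratic pair, the twist $A=E_F\ot\xi$ is modular by cyclic base change, and it has split multiplicative reduction at every $v\mid p$. Since $\SL_2(\Z_p)$ is perfect, (Sur) implies that every solvable extension of $F$ has Galois image containing $\SL_2(\Z_p)$ in $\operatorname{Aut}(T_pA)$. If $\chi$ is a CM character, then $(F,\xi\chi)$ is again a quadratic pair. The root number of $A$ over the field $M$ cut out by $\chi$ is $(-1)^d=1$, because the primes of bad reduction split in $M$. Hence
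\begin{equation}\label{E:root}
w(A\ot\chi)=w(A).
\end{equation}

\subsection{The two-variable $p$-adic $L$-functions}
By a \emph{critical point} we mean a pair of integers $(k,j)$ close to $(2,1)$ with $k\equiv2\bmod 2(p-1)$, $j\equiv1\bmod(p-1)$ and $0<j<k$. These are dense in a neighborhood of $(2,1)$ in $\Z_p^2$. An \emph{elementary unit} is a function $C_0\langle B_1\rangle^{k-2}\langle B_2\rangle^{s-1}$ with $C_0\in\Qbar^\times$ and $B_1,B_2\in\Z_p^\times$.

Let $F$ be $\Q$ or an allowable field of degree $d$, and let $\xi$ be a character of sign $\epsilon$ (totally even or totally odd) that is unramified at the primes dividing $N$. At a critical point put
\begin{gather*}
L^*(F,\xi,k,j)=\cE_p\cdot\Bigl(\frac{(j-1)!}{(2\pi\sqrt{-1})^{j-1}}\Bigr)^{d}L(f_k/F,\xi,j),\\
\cE_p=\prod_{v\mid p}\Bigl(1-\frac{q_v^{j-1}}{\xi(v)\alpha_v}\Bigr)\Bigl(1-\frac{\xi(v)q_v^{k-1-j}}{\alpha_v}\Bigr).
\end{gather*}
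Here $q_v=p^{f_v}$, $\alpha_v=a_p(k)^{f_v}$, and the second factor is omitted for $k=2$. By \cite{GS} and \cite[Theorem 6.8]{Mok}, there are non-zero constants $c_F^\epsilon(k)$, \emph{independent of $\xi$}, and functions $\sL(F,\xi)\in\cR$ such that, up to an elementary unit,
\begin{equation}\label{E:interp}
\sL(F,\xi)(k,j)=c_F^\epsilon(k)\,L^*(F,\xi,k,j).
\end{equation}
We take $c^\epsilon_\Q(2)=1/\Omega_E^\epsilon$. The restriction $\sL(F,\xi)(2,s)$ is the cyclotomic $p$-adic $L$-function of $E/F$ twisted by $\xi$. It is an Iwasawa function, and it is non-zero if $L(E/F,\xi\varkappa,1)\neq0$ for some non-trivial character $\varkappa$ of finite order of the cyclotomic $\Z_p$-extension. For $k>2$ we have $L^*(F,\xi,k,1)\neq0$, so $\sL(F,\xi)(k,1)$ is not identically zero.

\begin{lm}\label{L:ratio}
Let $\Phi_1,\Phi_2\in\cR$ with $\Phi_2(k,1)\not\equiv0$. Suppose that $\Phi_1(k,j)=r(k)\Phi_2(k,j)$ at all critical points, with $r(k)\neq0$. Then $\Phi_1\sim x^a\Phi_2$ for an integer $a$ that depends only on $r$.
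\end{lm}

\begin{proof}
By density $\Phi_1(k,s)\Phi_2(k,1)=\Phi_1(k,1)\Phi_2(k,s)$. So $\Phi_1/\Phi_2$ is a non-zero meromorphic function of $k$ that interpolates $r$.
\end{proof}

Let $F'/F$ be a cyclic extension of allowable fields. Let $(F',\xi')$ be an allowable pair such that $\Ind_{F'}^F\xi'=\bigoplus_i\xi_i$ is a sum of characters of the same sign $\epsilon$. Then Lemma \ref{L:ratio} gives
\begin{equation}\label{E:artinL}
\sL(F',\xi')\sim x^{t}\prod_i\sL(F,\xi_i),\quad\text{where $t$ depends only on $F'/F$ and $\epsilon$.}
\end{equation}

For $K/\Q$ there is no ambiguity. Let $\chi_K$ be the character of $K/\Q$. By Rohrlich's theorem \cite{Roh} there is a Dirichlet character $\xi$ of sign $\epsilon$, with conductor a power of a prime not dividing $DN$, such that $\xi(p)^2\neq1$ and $L(E,\xi,1)L(E,\xi\chi_K,1)\neq0$. Then $\sL(K,\xi|_{G_K})$ and $\sL(\Q,\xi)\sL(\Q,\xi\chi_K)$ are units, so $c_K^\epsilon/(c_\Q^\epsilon)^2$ is interpolated by a unit. We divide by this unit and assume from now on that $c_K^\epsilon=(c_\Q^\epsilon)^2$. Then $L_p(E/K,\psi,s)=\sL(K,\psi)(2,s)$.

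\subsection{The formula of Bertolini and Darmon}
Let $\cL_\psi(k)=\cL_p(\bdsf/K,\psi,k)$ be the square root $p$-adic $L$-function of \cite[\S3]{BD09}. Its interpolation formula and \eqref{E:interp} show that, up to an elementary unit,
\begin{equation}\label{E:sqrt}
\sL(K,\psi)(k,k/2)=\cL_\psi(k)\cL_{\psi^{-1}}(k).
\end{equation}
Moreover
\begin{equation}\label{E:BD}
\cL_\psi(2)=0,\qquad\cL'_\psi(2)\in\Qbar^\times\cdot\lambda(P_\psi).
\end{equation}
These results are in \cite[\S\S3--4]{BD09} for $c=1$; see \cite{LMH} and \cite{DR} for general $c$. For $\psi^2\neq1$ the Frobenius conjugate of $P_\psi$ is related to $P_{\psi^{-1}}$ and not to $P_\psi$. We therefore keep the trace in $\lambda$, as in \cite[(7.2)]{HY}.

\subsection{Rankin--Selberg $p$-adic $L$-functions}
Let $(F,\xi)$ be a quadratic pair, $\chi$ a CM character and $M$ the field cut out by $\chi$. Let $\Gamma=\Gamma^+\times\Gamma^-$, where $\Gamma^+\simeq\Z_p$ and $\Gamma^-\simeq\Z_p^d$ are the Galois groups of the cyclotomic and anticyclotomic extensions of $M$. Let $\mathbf t=(t_1,\dots,t_d)$ be logarithmic coordinates on the characters of $\Gamma^-$ near $1$, and let $\cR_M$ be the ring of convergent power series in $x,y,\mathbf t$.

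Hida's Rankin--Selberg $p$-adic $L$-function of $\bdsf_F\ot\xi$ over $M$ is regular at $x=y=\mathbf t=0$ (\cite{Hida}, \cite[\S7.3]{Wan}, \cite[Theorem A]{Dis23}). Let $\sL(M,\xi)\in\cR_M$ be its germ. Up to a unit, its value at a critical point with $\mathbf t=0$ is
\[c_F'(k)\,L^*(F,\xi,k,j)\,L^*(F,\xi\chi,k,j).\]
Here $c'_F(k)^{-1}$ is the adjoint $L$-value of $f_k$ over $F$ with its modified Euler factor at $p$, which does not depend on $\xi$ or $\chi$. By Lemma \ref{L:ratio} there is an integer $a_F$, \emph{depending only on $F$}, such that
\begin{equation}\label{E:RS}
\sL(M,\xi)|_{\mathbf t=0}\sim x^{-a_F}\sL(F,\xi)\sL(F,\xi\chi).
\end{equation}

\subsection{Twists of analytic rank zero}
We shall use the following results.

\begin{thm}[Friedberg and Hoffstein {\cite[Theorems A and B]{FH}}]\label{T:FH}
Let $\pi$ be a unitary cuspidal representation of $\GL_2$ over a number field. Consider the quadratic characters $\chi$ that agree with a given one at a finite set of places. Suppose either that $\pi$ is not self-dual, or that $\pi\ot\chi$ has root number $+1$ for one such $\chi$. Then $L(\frac12,\pi\ot\chi)\neq0$ for infinitely many such $\chi$.
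\end{thm}

\begin{thm}\label{T:rank0}
Let $(F,\xi)$ be a quadratic pair and $A=E_F\ot\xi$. If $L(A,1)\neq0$, then $A(F)$ and $\Sha(A/F)$ are finite, and $\sL(F,\xi)(2,s)$ vanishes to order exactly $e$ at $s=1$.
\end{thm}

\begin{proof}
The finiteness is \cite[Theorem A]{Zha}, which applies because $A$ has a prime of multiplicative reduction. By the exceptional zero formula (\cite{Spi}, \cite{BDJ}), the order is at least $e$ and the $e$-th derivative is a non-zero multiple of $\cL_p(E)^eL(A,1)$. Finally $\cL_p(E)\neq0$ by \cite{BDGP}.
\end{proof}

\section{Selmer complexes}

\subsection{The algebraic $p$-adic $L$-functions}
Put $V=V_pE$, and let $\mathbf V$ be the Galois representation of $\bdsf$ that specializes to $V$. Its restriction to $G_{\Q_p}$ has an unramified quotient $\mathbf V^-$ of rank one, on which the arithmetic Frobenius acts by $a_p(k)$. Put $W=\mathbf V\ot\langle\varepsilon_{\rm cyc}\rangle^{1-s}$, with its submodule $W^+$ and quotient $W^-$ at $p$. The Kummer dual of $W$ is obtained by the substitution $y\mapsto-y$.

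Let $(F,\xi)$ be an allowable pair. Let $S$ be a finite set of places containing those above $N\infty$ and those where $\xi$ ramifies. Consider the Selmer complex \cite{Nek06}
\[C(F,\xi)=\operatorname{Cone}\Bigl(R\Gamma(G_{F,S},W\ot\xi)\to\bigoplus_{v\mid p}R\Gamma(F_v,W^-\ot\xi)\Bigr)[-1].\]
It is formed over $\bI\llbracket\Gamma^+\rrbracket$, and we extend scalars to $\cR$. For $v\nmid p$ the representations $V\ot\xi^{\pm1}$ have no $G_{F_v}$-invariants, so the local complex at $v$ is acyclic over $\cR$. Hence neither $S$ nor the local conditions away from $p$ play a role.

The complex $C(F,\xi)$ is perfect, has Euler characteristic zero and commutes with base change. Its fibre at the origin has cohomology only in degrees $1$ and $2$, since $V\ot\xi$ is irreducible. So it is represented by a square matrix over $\cR$ that vanishes at the origin. Let $\sD(F,\xi)\in\cR$ be the determinant of this matrix, which is well defined up to a unit. In the situation of \eqref{E:artinL}, Shapiro's lemma gives
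\begin{equation}\label{E:artinD}
\sD(F',\xi')\sim\prod_i\sD(F,\xi_i).
\end{equation}
Twisting $W\ot\xi$ over $M$ by the universal character of $\Gamma^-$, we define $\sD(M,\xi)\in\cR_M$ in the same way. It satisfies
\begin{equation}\label{E:RSD}
\sD(M,\xi)|_{\mathbf t=0}\sim\sD(F,\xi)\sD(F,\xi\chi).
\end{equation}

\subsection{Leading forms}
The following computation is of the kind made in \cite[\S11.4]{Nek06} and \cite{Ven}. Let $\widetilde H^1(\xi)$ be the first cohomology of the fibre of $C(F,\xi)$ at the origin, and put $\Sel(F,\xi)=H^1_f(F,V\ot\xi)$. For $v\mid p$ we have $F_v=K_p$, and over this field $V^-$ is trivial and $V^+=\Q_p(1)$. There is an exact sequence
\[0\to\bigoplus_{v\mid p}H^0(F_v,V^-\ot\xi)\to\widetilde H^1(\xi)\to\Sel(F,\xi)\to0.\]
Let $\mathbf q_v$ be the image of $1\in H^0(F_v,V^-\ot\xi)$. Every $u\in\widetilde H^1(\xi)$ has a component $u_v\in H^1(F_v,V^+\ot\xi)=K_p^\times\mathbin{\widehat\ot}\Qbar_p$, which lifts the localization of its Selmer class through the Tate uniformization. The component of $\mathbf q_v$ is $q_E^{\pm1}$ at $v$ and is trivial at the other primes above $p$.

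The linear part of the matrix defining $\sD(F,\xi)$ is the Bockstein map. By global duality we view it as a pairing
\[B:\widetilde H^1(\xi)\times\widetilde H^1(\xi^{-1})\to\Qbar_px\oplus\Qbar_py.\]
If $\det B\neq0$, then $\det B$ is the leading form of $\sD(F,\xi)$ up to a constant. For $z\in K_p^\times$ put
\[l_\pm(z)=\tfrac x2\log_q\rmN z\pm y\log_p\rmN z,\qquad\rmN=\rmN_{K_p/\Q_p}.\]

\begin{lm}\label{L:bock}
We have $B(\mathbf q_v,u')=\pm l_+(u'_v)$ and $B(u,\mathbf q_v)=\pm l_-(u_v)$.
\end{lm}

\begin{proof}
The class $\mathbf q_v$ comes from the morphism $R\Gamma(F_v,W^-)[-1]\to C(F,\xi)$. This morphism commutes with the Bockstein maps up to sign, and its transpose sends $u'$ to $u'_v$. The Bockstein of $1\in H^0(F_v,V^-)$ is the differential of the character $W^-$. By local class field theory this character is $z\mapsto a_p(k)^{\ord_p\rmN z}\langle\rmN z\rangle^{s-1}$. Since $a_p'(2)/a_p(2)=-\frac12\cL_p(E)$ by \cite{GS}, and $s-1=y+x/2$, the differential is $l_+$. This proves the first formula. The second is the same statement for the Kummer dual.
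\end{proof}

On the line $x=0$ the pairing $B$ is, up to sign, $y$ times the extended cyclotomic height pairing. Since $\log_pq_E\neq0$, every Selmer class has a unique lift $u$ with $\log_p\rmN u_v=0$ for all $v\mid p$. The height pairing of these lifts is Schneider's pairing $\langle\,,\,\rangle_p$ \cite[\S11.4]{Nek06}.

\begin{prop}\label{P:lead}
\begin{enumerate}
\item If $(F,\xi)$ is a quadratic pair with $\Sel(F,\xi)=0$, then $[\sD(F,\xi)]=[y^e]$.
\item Let $\phi\in\Psi$. Suppose that $\Sel(K,\phi)$ and $\Sel(K,\phi^{-1})$ are spanned by classes $Q$ and $Q'$ with $\lambda(Q)\lambda(Q')\neq0$. Then $[\sD(K,\phi)]$ is the class of a quadratic form $\Delta_\phi(x,y)$ with
\[\Delta_\phi(1,0)=\pm\tfrac14\lambda(Q)\lambda(Q'),\qquad\Delta_\phi(0,1)=\pm2\log_pq_E\cdot\langle Q,Q'\rangle_p.\]
\end{enumerate}
\end{prop}

\begin{proof}
We have $l_\pm(q_E)=\pm2y\log_pq_E$. In case (1) the $\mathbf q_v$ form a basis, in which $B$ is diagonal with these entries. In case (2) take the bases formed by $\mathbf q_p$ and the lifts of $Q$ and $Q'$ described above. By Lemma \ref{L:bock} the matrix of $B$ is, up to the signs of its entries,
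\[\begin{pmatrix}2y\log_pq_E&\frac x2\lambda(Q')\\[2pt]\frac x2\lambda(Q)&y\langle Q,Q'\rangle_p+b_0x\end{pmatrix}\]
for some constant $b_0$. Its determinant is non-zero on $y=0$, and we take it for $\Delta_\phi$.
\end{proof}

\subsection{A result of Wan}
The following is the case of \cite[Theorem 3]{Wan} in which the tame level has no inert prime factor. The hypotheses are also discussed in \cite[\S3]{BCS}.

\begin{thm}[Wan]\label{T:Wan}
Let $F$ be a totally real field of even degree in which $p\geq5$ is unramified. Let $\boldsymbol g$ be an ordinary Hida family over $F$ of parallel weight and trivial character, with residual representation $\bar\rho$. Let $M/F$ be a CM quadratic extension, not contained in the narrow Hilbert class field, in which the primes dividing $p$, the tame level or the discriminant of $F$ split. Assume that
\begin{itemize}
\item $\bar\rho$ is $p$-distinguished and absolutely irreducible on $G_M$ and on $G_{F(\mu_p)}$;
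\item $\bar\rho$ has a minimal modular lifting;
\item there is no prime $v$ with $q_v\equiv-1\bmod p$ such that $\bar\rho$ is absolutely irreducible on the decomposition group at $v$ and absolutely reducible on the inertia group.
\end{itemize}
Then the $p$-adic $L$-function of $\boldsymbol g$ over $M$ divides the characteristic ideal of the dual of the Greenberg Selmer group in $\bI\llbracket\Gamma\rrbracket$.
\end{thm}

The case excluded in \emph{loc.\ cit.} for $p=5$ requires $[F(\mu_5):F]=2$, which cannot happen when $5$ is unramified in $F$.

\begin{cor}\label{C:Wan}
For a quadratic pair $(F,\xi)$ and a CM character $\chi$, the function $\sL(M,\xi)$ divides $\sD(M,\xi)$ in $\cR_M$.
\end{cor}

\begin{proof}
We apply the theorem to $\bdsf_F\ot\xi$. The first hypothesis follows from (Sur) and the fact that $p$ is unramified in $F$. For the second, lower the level of the newform of $E$ by \cite{Rib}, base change to $F$, which is unramified at $N$, and twist by $\xi$. The third holds because $E$ is semistable, so that $\bar\rho$ is absolutely reducible on every decomposition group.

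Wan's function is a multiple of $\sL(M,\xi)$ in $\cR_M$. The factor is a generator of the congruence ideal times finitely many Euler factors, which are units at the origin. The local cohomology groups away from $p$ vanish at the origin too. So by \cite[\S9.6]{Nek06}, the dual Selmer group differs there from the second cohomology of the Selmer complex only by subquotients of the inertia coinvariants of $W^\pm$, twisted by the universal character of $\Gamma^-$, at the primes $w\mid p$. The inertia group at $w$ has image of rank $[M_w:\Q_p]=2$ in $\Gamma^-$, so these coinvariants are supported in codimension two. Thus $\sD(M,\xi)$ generates the characteristic ideal at the origin.
\end{proof}

\section{The main conjecture at the exceptional point}

In this section we fix a quadratic pair $(F,\xi)$ and a CM character $\chi$ with field $M$. Put $A=E_F\ot\xi$, $T=T_pA$ and $\Lambda=\Z_p\llbracket\Gamma^-\rrbracket$. Let $\fn$ be the conductor of $A$. All its prime factors split in $M$.

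\subsection{Theta elements}
Let $\fd$ be a square-free product of primes of $F$ that are inert in $M$. Consider the quaternion algebra over $F$ of finite discriminant $\fd$ that is split at no real place or at one real place, according as $\fd$ has an even or an odd number of prime factors. Let $X_\fd$ be the associated finite Shimura set or Shimura curve of level $\widehat F^\times\widehat R^\times$, where $R$ is an Eichler order of level $\fn$. We fix local embeddings of $M$ at the primes dividing $\fn$. They determine on each $X_\fd$ a system of CM points $x_a$ of conductor $p^a$, $a\geq1$, such that the trace of $x_{a+1}$ to the ring class field $M[p^a]$ is $\prod_{v\mid p}U_v\cdot x_a$.

Suppose that $X_\fd$ is finite. An \emph{eigenform modulo $p^n$} is a linear map $\varphi:\Z[X_\fd]\to\Z/p^n$ through which $T_v$ acts by $a_v(A)$ for $v\nmid\fn\fd$ and $U_v$ acts by $1$ for $v\mid p$. We do not require $\varphi$ to be surjective, or even non-zero. The elements $\sum_{\sigma\in\Gal(M[p^a]/M)}\varphi(x_a^\sigma)\sigma^{-1}$ are compatible and define $\theta(\varphi)\in\Lambda/p^n$.

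The Jacquet--Langlands transfer of $A$ is a $\Z$-valued eigenform on $X_1$, and it defines $\theta\in\Lambda$ in the same way. Let $\iota$ be the involution of $\Lambda$ induced by inversion. The explicit Waldspurger formula (\cite{Hung}, \cite{Dis17}) gives
\begin{equation}\label{E:Wald}
\sL(M,\xi)|_{x=y=0}\sim\theta\cdot\theta^\iota.
\end{equation}

\begin{lm}\label{L:CV}
We have $\theta\neq0$.
\end{lm}

\begin{proof}
Fix $v_0\mid p$ and let $\Gamma_0^-\simeq\Z_p^2$ be the maximal torsion-free quotient of $\Gamma^-$ that is unramified outside $v_0$. The CM points of $v_0$-power conductor define an element $\theta'\in\Z_p\llbracket\Gamma^-_0\rrbracket$. It is non-zero by \cite[Theorem 1.4]{CV} and the Waldspurger formula. By the norm relations, the image of $\theta$ is a unit times $\theta'\prod_{v\neq v_0}(1-\mathrm{Fr}_w)$, where $v\mid p$ and $w$ is a prime of $M$ above $v$. Write a power of $w$ as $(\pi)$. Since $\pi/\bar\pi$ is not a root of unity, $\mathrm{Fr}_w\neq1$ in $\Gamma^-_0$. The lemma follows because $\Z_p\llbracket\Gamma_0^-\rrbracket$ is a domain.
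\end{proof}

\subsection{The reciprocity laws}
A prime $\ell$ of $F$ is \emph{$n$-admissible} if it is inert in $M$, $q_\ell\not\equiv\pm1\bmod p$ and $a_\ell(A)\equiv q_\ell+1\bmod p^n$. Then $T/p^n$ is the sum of the eigenlines of Frobenius with eigenvalues $1$ and $q_\ell$, and $\ell$ splits completely in every $M[p^a]/M$. Accordingly $H^1(M_\ell,T/p^n\ot\Lambda)$ is the direct sum of an \emph{unramified} line and an \emph{ordinary} line, each free of rank one over $\Lambda/p^n$.

\begin{prop}\label{P:recip}
Let $\fd$ be a product of an even number of distinct $n$-admissible primes, $\varphi$ an eigenform modulo $p^n$ on $X_\fd$, and $\ell\nmid\fd$ an $n$-admissible prime. There is a class $\kappa\in H^1(M,T/p^n\ot\Lambda)$ with the following properties.
\begin{enumerate}
\item It is unramified outside $\fn\fd\ell$ and ordinary at the primes dividing $\fd\ell$. For $w\mid p$ its image in $H^1(I_w,T^-/p^n\ot\Lambda)$ is zero.
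\item Up to a unit, $\loc_\ell\kappa=\theta(\varphi)$.
\item For every $n$-admissible $\ell'\nmid\fd\ell$ there is an eigenform $\varphi'$ modulo $p^n$ on $X_{\fd\ell\ell'}$ such that $\loc_{\ell'}\kappa=\theta(\varphi')$ up to a unit.
\end{enumerate}
\end{prop}

\begin{proof}
These are the two reciprocity laws of \cite{BD05}. We refer to \cite{Lon} and \cite{Nek12} for the reduction of Shimura curves over $F$ and of their CM points, and we give the construction in a form that needs neither multiplicity one nor Ihara's lemma.

Let $J$ be the Jacobian of $X_{\fd\ell}$. Let $\mathbf T$ be the $\Z_p$-algebra generated by the $T_v$ acting on $J$, localized at the ideal $\fm$ of $A[p]$. By \cite{Car} there is a representation $\rho_{\mathbf T}:G_F\to\GL_2(\mathbf T)$ with the expected traces, and $\mathbf T[G_F]$ acts on $(T_pJ)_\fm$ through $\mathrm M_2(\mathbf T)$. Hence
\[(T_pJ)_\fm=\rho_{\mathbf T}\ot_{\mathbf T}Y\]
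for a $\mathbf T$-module $Y$, on which the $U_v$ for $v\mid p$ also act. (If $\mathbf T=0$, all maps below are zero.)

By the theorem of \v Cerednik and Drinfeld, $J$ has split toric reduction over $M_\ell$. The vertices of the dual graph $\mathcal G$ form two copies of $X_\fd$, with adjacency operator $T_\ell$. The toric part of $(T_pJ)_\fm$ is $H^1(\mathcal G,\Z_p)_\fm(1)$. Since $q_\ell\not\equiv\pm1$, it is the $q_\ell$-eigenspace of Frobenius, and so $Y\simeq H^1(\mathcal G,\Z_p)_\fm$. The group $\mathcal C$ of connected components is a quotient of $H^1(\mathcal G,\Z)$. The stabilizers in $\mathcal G$ have order prime to $p$, because $p\geq5$ is unramified in $F$. So $\mathcal C\ot\Z_p$ is also the group of divisors on the vertices that have degree zero on each connected component, modulo the image of the Laplacian.

The function $(\varphi,\varphi)$ on the vertices is harmonic, since $T_\ell$ acts by $q_\ell+1$ through $\varphi$. It therefore defines a Hecke-equivariant map
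\[\widetilde\varphi:Y\to\mathcal C_\fm\to\Z/p^n.\]
Its image is cyclic, say of order $p^{n'}$, and $\mathbf T$ acts on it through the eigenvalues of $A$. By \cite{Car}, $\rho_{\mathbf T}\ot\Z/p^{n'}\simeq T/p^{n'}$. Thus $1\ot\widetilde\varphi$ is a $G_F$-equivariant map
\[\pi:T_pJ\to T/p^{n'}\hookrightarrow T/p^n\qquad\text{with }\pi\circ U_v=\pi\text{ for }v\mid p.\]
As $\fm$ is not Eisenstein, $x_a$ defines an element of $(J(M[p^a])\ot\Z_p)_\fm$. The images under $\pi$ of the Kummer classes of these elements are norm compatible. We let $\kappa$ be the resulting class over the anticyclotomic extension.

(1) Kummer classes are unramified at the primes of good reduction not dividing $p$. At a prime dividing $\fd\ell$ they come from the toric part of $(T_pJ)_\fm$, which $\pi$ maps to the ordinary eigenline.

Let $w\mid p$. Then $J$ is semistable at $w$. Let $T^0\subset T_pJ$ be the Tate module of its formal group. The quotient $T_pJ/T^0$ is torsion-free and unramified \cite[\S4]{CG}. Since $M_w/\Q_p$ is unramified and $p>2$, the module $T^0/p$, which comes from a connected finite flat group scheme, has no non-zero unramified quotient. So $\pi$ maps $T^0$ to zero in $T^-/p^n$. Now let $P$ be a point of $J$ over a finite extension of $M_w$ with inertia group $I$. A multiple of $P$ lies in the formal group. Hence the image of $P$ in the torsion-free group $\Hom(I,T_pJ/T^0)$ is zero, and the last claim of (1) follows.

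(2) The restriction to inertia of the Kummer class of a point of $J(M_\ell)$ is given by its image in $\mathcal C$. For the class of a divisor this image is the corresponding sum of vertices. The CM points of $X_{\fd\ell}$ reduce to vertices, and they reduce to the CM points of $X_\fd$ compatibly with the action of the ring class groups. The remaining choices change the result by an element of $\Gamma^-$ and a sign. So (2) follows from the definition of $\pi$.

(3) The supersingular points of $X_{\fd\ell}$ modulo $\ell'$ are defined over the residue field $\mathbf F$ of $M_{\ell'}$, and they are identified Hecke-equivariantly with $X_{\fd\ell\ell'}$. Let $\varphi'$ be the composite
\[\Z[X_{\fd\ell\ell'}]\to(J(\mathbf F)\ot\Z_p)_\fm\to H^1(\mathbf F,T/p^n)\simeq\Z/p^n,\]
where the second map is induced by $\pi$. It is an eigenform. CM points reduce to CM points, and (3) follows.
\end{proof}

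\subsection{Patched Selmer groups}
Let $\mathbf k/\Q_p$ be a finite extension with ring of integers $\cO$. Let $S$ consist of the archimedean places, the primes dividing $\fn$ and the primes ramified in $M$. Let $\vartheta_0:\Gamma^-\to\cO^\times$ be a character that is \emph{ramified at every prime above $p$}. We take it so close to $1$ that $\sD(M,\xi)$ is defined at $\vartheta_0$ by its Selmer complex, and that $V_pA\ot\vartheta_0^{\pm1}$ has no local invariants at the finite places of $S$ not dividing $p$. For a homomorphism $\mu:\Gamma^-\to\Z_p$ put
\[\vartheta_z=\vartheta_0\cdot(1+z)^\mu,\qquad T_m=\Ind_M^F(T\ot\vartheta_z)\bmod z^m.\]
The module $T_m$ carries a perfect alternating pairing with values in $\cO[z]/z^m(1)$. So the local Tate pairings on its first cohomology are symmetric.

An \emph{auxiliary prime} is a sequence $\bl=(\ell_n)$, with $\ell_n$ $n$-admissible, whose Frobenius elements converge in $G_{F,S}$ to an element $g\notin G_M$ that acts on $T$ with eigenvalues $1$ and $u\not\equiv\pm1\bmod p$. By the Chebotarev density theorem every such $g$ comes from an auxiliary prime, which can be chosen termwise distinct from finitely many given ones.

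Let $\bl_1,\dots,\bl_j$ be termwise distinct auxiliary primes. For fixed $m,i$ and large $n$, consider the Selmer group of $T_m/p^i$ defined by the following conditions: the ordinary lines at $\ell_{1,n},\dots,\ell_{j,n}$, the image of the cohomology of $T^+$ above $p$, no condition at the other places of $S$, and the unramified condition elsewhere. Its order is bounded independently of $n$. Following \cite{Swe}, take the limit of these groups along a fixed non-principal ultrafilter on the integers $n$, then the inverse limit over $i$, and then invert $p$. We obtain a $\mathbf k[z]/z^m$-module $\Sel_j(m)$ of finite length. The group $\Sel_0(m)$ is the usual Selmer group. At any auxiliary prime the local cohomology becomes a hyperbolic plane over $\mathbf k[z]/z^m$, spanned by the unramified and the ordinary line.

Both limits are exact on the finite groups involved and respect duality. The local cohomology of $T_m/p^i$ at the places of $S$ not dividing $p$ is killed by a power of $p$ that depends only on $m$. So are the inertia invariants of the quotients $T^-_m/p^i$ above $p$, since $\vartheta_0$ is ramified there. Also $T_m/p^i$ has no global invariants. The long exact cohomology sequence and Poitou--Tate duality therefore give the following.
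\begin{itemize}
\item[(a)] For $m'\leq m$ we have $\Sel_j(m')\simeq\Sel_j(m)[z^{m'}]$.
\item[(b)] If the condition at one auxiliary prime is dropped, the image of the resulting Selmer group in the hyperbolic plane at that prime is its own orthogonal complement.
\end{itemize}
By (a), $\varinjlim_m\Sel_j(m)$ is the sum of a divisible $\mathbf k\llbracket z\rrbracket$-module of some corank $r_j$ and a module of some finite length $\tau_j$. Thus
\[\len\Sel_j(m)=r_jm+\tau_j\qquad(m\gg0).\]
The module $\Sel_j(\infty)=\varprojlim_m\Sel_j(m)$ is free of rank $r_j$ over $\mathbf k\llbracket z\rrbracket$, and its reduction modulo $z$ injects into $\Sel_j(1)$. The group $\Sel_0(m)$ is the first cohomology of the Selmer complex along $\vartheta_z$ modulo $z^m$, because $T^-\ot\vartheta_0$ has no local invariants. Hence
\begin{equation}\label{E:length}
\ord_z\sD(M,\xi)(\vartheta_z)=\tau_0\qquad\text{if }r_0=0,
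\end{equation}
where we have set $x=y=0$.

\begin{lm}\label{L:linear}
Let $\{\Sel,\Sel'\}=\{\Sel_{j-1},\Sel_j\}$, with invariants $(r,\tau)$ and $(r',\tau')$, and write $\loc$ for the localization at $\bl_j$.
\begin{enumerate}
\item Exactly one of $\loc\Sel(\infty)$ and $\loc\Sel'(\infty)$ is non-zero. If $\loc\Sel(\infty)$ is $z^\beta$ times its local line, then $r'=r-1$ and $\tau'=\tau+2\beta$.
\item If $\loc\Sel(1)\neq0$, then $\Sel'(1)$ is the kernel of $\loc$ on $\Sel(1)$.
\end{enumerate}
\end{lm}

\begin{proof}
Write the plane over $\mathbf k[z]/z^m$ as $L\oplus L'$, where $L$ and $L'$ are the conditions for $\Sel$ and $\Sel'$. The image in (b) is isotropic, so the product of the two coordinates vanishes on it. A general element of the image attains the minimal valuation in both coordinates. Since the image has length $m$, it equals $z^{m-b}L\oplus z^bL'$ for some $b=b(m)$ with $0\leq b\leq m$. The two summands are $\loc\Sel(m)$ and $\loc\Sel'(m)$, and the two kernels coincide. Hence
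\[\len\Sel(m)-\len\Sel'(m)=2b(m)-m.\]
The case $m=1$ gives (2).

The group $\Sel(m)$ is generated by the image of $\Sel(\infty)$ and by elements killed by $z^\tau$. So $b(m)$ is bounded if $\loc\Sel(\infty)=0$, and $b(m)=m-\beta$ for large $m$ otherwise. The same applies to $\Sel'$ and $m-b(m)$. This proves (1).
\end{proof}

\begin{lm}\label{L:cheb}
Every non-zero $u_0\in\Sel_0(1)$ has non-zero localization at some auxiliary prime.
\end{lm}

\begin{proof}
Put $V_1=T_1[1/p]=V_pA\ot\Ind_M^F\vartheta_0$. Let $F_\infty$ be the compositum of $F(T)$ and the anticyclotomic extension of $M$. The group $\Gal(F_\infty/F)$ contains a copy of $\SL_2(\Z_p)$ that acts trivially on the anticyclotomic extension. It follows that $V_1$ is absolutely irreducible, as $\vartheta_0^2\neq1$, and that a central element acts on $V_1$ by $-1$. So the restriction of $u_0$ to $G_{F_\infty}$ is a non-zero equivariant homomorphism, and its image spans $V_1$.

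Since $p$ is unramified in $M$, there is an element $g\notin G_M$ with eigenvalues $1$ and $u\not\equiv\pm1$ on $T$. Its eigenvalues on $V_1$ are $\pm1,\pm u$, so $(g-1)V_1\neq V_1$. We have $u_0(hg)=u_0(h)+u_0(g)$ for $h\in G_{F_\infty}$. Choose $h$ such that this is not in $(g-1)V_1$, and take an auxiliary prime attached to $hg$.
\end{proof}

\subsection{The Euler system bound}

\begin{prop}\label{P:bound}
If $\theta(\vartheta_z)\neq0$, then $\ord_z\sD(M,\xi)(\vartheta_z)\leq2\ord_z\theta(\vartheta_z)$.
\end{prop}

\begin{proof}
We shall choose $\bl_1,\bl_2,\dots$ successively. For each $n$, apply Proposition \ref{P:recip} repeatedly to $\ell_{1,n},\ell_{2,n},\dots$, starting from the eigenform of $A$ on $X_1$. Specialize along $\vartheta_z$ and pass to the limit. We obtain $\theta_j\in\cO\llbracket z\rrbracket$ for even $j$, with $\theta_0=\theta(\vartheta_z)$, and $\kappa_j\in\Sel_j(\infty)$ for odd $j$. These depend only on $\bl_1,\dots,\bl_j$. The classes $\kappa_j$ satisfy the condition at $p$ by Proposition \ref{P:recip}(1), because the unramified classes of $T_m^-/p^i$ have bounded exponent. For even $j$ we have, up to units,
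\[\loc_{\bl_{j+1}}\kappa_{j+1}=\theta_j,\qquad\loc_{\bl_{j+2}}\kappa_{j+1}=\theta_{j+2}.\]

First we show that $r_0=0$. Otherwise Lemma \ref{L:cheb} gives an $\bl_1$ at which $\Sel_0(\infty)$ has non-zero localization. Then $\Sel_1(\infty)$ has zero localization there by Lemma \ref{L:linear}, which contradicts $\theta_0\neq0$.

Now suppose that $j$ is even, $\theta_j\neq0$, $r_j=0$ and $\Sel_j(1)\subset\Sel_0(1)$. Put
\[\delta_j=2\ord_z\theta_j-\tau_j.\]
If $\Sel_j(1)=0$, then $\tau_j=0$ and $\delta_j\geq0$. If not, choose $\bl_{j+1}$ at which $\Sel_j(1)$ has non-zero localization. By Lemma \ref{L:linear}, $\Sel_{j+1}(1)$ has codimension one in $\Sel_j(1)$, and $\Sel_{j+1}(\infty)$ is free of rank one. Let $\zeta$ be a generator, let $\beta$ be the valuation of $\loc_{\bl_{j+1}}\zeta$, and write $\kappa_{j+1}=\gamma\zeta$. Then
\[\tau_j=\tau_{j+1}+2\beta,\qquad\ord_z\theta_j=\ord_z\gamma+\beta.\]
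The reduction of $\zeta$ modulo $z$ is a non-zero element of $\Sel_0(1)$. Choose $\bl_{j+2}$ at which it has non-zero localization. By Lemma \ref{L:linear} again, $\Sel_{j+2}(1)$ has codimension one in $\Sel_{j+1}(1)$, and
\[r_{j+2}=0,\qquad\tau_{j+2}=\tau_{j+1},\qquad\ord_z\theta_{j+2}=\ord_z\gamma.\]
So our assumptions hold for $j+2$, and $\delta_{j+2}=\delta_j$. The dimension of $\Sel_j(1)$ drops at each step, so the process stops, and $\delta_0\geq0$. The proposition follows from \eqref{E:length}.
\end{proof}

\begin{thm}\label{T:MC}
We have $\sL(M,\xi)\sim\sD(M,\xi)$ in $\cR_M$.
\end{thm}

\begin{proof}
By Corollary \ref{C:Wan} we can write $\sD(M,\xi)=Z\cdot\sL(M,\xi)$ with $Z\in\cR_M$. Suppose that $Z$ vanishes at the origin. Then the zero set of $Z|_{x=y=0}$ has codimension at most one near $\mathbf t=0$. The characters of $\Gamma^-$ that are unramified at a given $w\mid p$ form a locus of codimension two. So $Z$ vanishes at some $\vartheta_0$, arbitrarily close to $1$ and defined over a finite extension of $\Q_p$, that is ramified at every prime above $p$.

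By Lemma \ref{L:CV} we can choose $\mu$ such that $\theta(\vartheta_z)\theta(\vartheta_z^{-1})\neq0$. Then \eqref{E:Wald} gives
\[\ord_z\sD(M,\xi)(\vartheta_z)>\ord_z\theta(\vartheta_z)+\ord_z\theta(\vartheta_z^{-1}).\]
The characters $\vartheta_z$ and $\vartheta_z^{-1}$ have the same induction to $F$, so the left side is the same for both. Applying Proposition \ref{P:bound} to both of them, we reach a contradiction.
\end{proof}

\section{Descent to the real quadratic field}

\subsection{Removing the CM field}
By Theorem \ref{T:MC}, \eqref{E:RS} and \eqref{E:RSD}, the function $\sD(F,\xi)$ is non-zero for every quadratic pair. For an allowable pair with $\sD(F,\xi)\neq0$ put
\[\sU(F,\xi)=\sL(F,\xi)/\sD(F,\xi).\]
For a quadratic pair and a CM character $\chi$, the same results give
\begin{equation}\label{E:pair}
\sU(F,\xi)\,\sU(F,\xi\chi)\sim x^{a_F}.
\end{equation}
Let $\chi'$ be a CM character for $(F,\xi\chi)$. Since $a_F$ depends only on $F$, two applications of \eqref{E:pair} give
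\begin{equation}\label{E:twist}
\sU(F,\xi\chi\chi')\sim\sU(F,\xi).
\end{equation}

\begin{prop}\label{P:nu}
For every quadratic pair we have $\nu(\sU(F,\xi))=1$.
\end{prop}

\begin{proof}
Put $A=E_F\ot\xi$. We treat three cases.

Suppose first that $L(A,1)\neq0$. By \eqref{E:root} and Theorem \ref{T:FH} there is a CM character $\chi$ with $L(A\ot\chi,1)\neq0$. By Theorem \ref{T:rank0} and Proposition \ref{P:lead}(1), both $\sD(F,\xi)$ and $\sD(F,\xi\chi)$ have leading form proportional to $y^e$. By Theorem \ref{T:rank0}, the functions $\sL(F,\xi)$ and $\sL(F,\xi\chi)$ are not divisible by $x$, and their leading forms have degree at most $e$. Applying $\nu$ to \eqref{E:pair}, we find that the product of these two forms is proportional to $y^{2e}$. So each is proportional to $y^e$, and $\nu(\sU(F,\xi))=1$.

Suppose next that $w(A)=1$. Choose a CM character $\chi$ with $L(A\ot\chi,1)\neq0$. The claim follows from \eqref{E:pair} and the first case applied to $(F,\xi\chi)$.

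In general, choose $\chi$ and $\chi'$ as in \eqref{E:twist}, and let $F'$ be the quadratic extension of $F$ cut out by $\chi\chi'$. It is totally real, and $(F',\xi|_{G_{F'}})$ is a quadratic pair. By \eqref{E:root} the root number of $A$ over $F'$ is $w(A)^2=1$. The second case, together with \eqref{E:artinL}, \eqref{E:artinD} and \eqref{E:twist}, gives
\[1=\nu\bigl(\sU(F',\xi|_{G_{F'}})\bigr)=\nu(\sU(F,\xi))\,\nu(\sU(F,\xi\chi\chi'))=\nu(\sU(F,\xi))^2.\]
The claim follows because $\nu$ takes values in a torsion-free group.
\end{proof}

\subsection{The Galois orbit of $\psi$}
The next result holds whatever the ranks of the Selmer groups are.

\begin{thm}\label{T:orbit}
The functions $\sD(K,\phi)$ for $\phi\in\Psi$ are non-zero, and there is an integer $b\leq0$ such that
\[\Bigl[\prod_{\phi\in\Psi}\sL(K,\phi)\Bigr]=\Bigl[x^b\prod_{\phi\in\Psi}\sD(K,\phi)\Bigr].\]
\end{thm}

\begin{proof}
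Let $m$ run over the divisors of the order of $\psi$ if $\psi$ is even, and over its odd divisors if $\psi$ is odd. Let $F_m$ be the field cut out by $\psi^m$ in the first case and by $\psi^{2m}$ in the second. Put $\xi_m=\psi^m|_{G_{F_m}}$. The prime $p\cO_K$ splits completely in $H$, so $(F_m,\xi_m)$ is a quadratic pair. The representation $\Ind_{F_m}^K\xi_m$ is the sum of the distinct powers of $\psi^m$ that have sign $\epsilon$. With $\boldsymbol\mu$ the M\"obius function, we get
\begin{equation}\label{E:mobius}
\sum_{\phi\in\Psi}\phi=\sum_m\boldsymbol\mu(m)\Ind_{F_m}^K\xi_m.
\end{equation}

Let $\chi$ be a totally odd quadratic character of $G_K$ that is split at the primes dividing $2cDN$ and ramified at some finite prime. Let $\chi'$ be another such character that is also split wherever $\chi$ ramifies. Their restrictions to each $F_m$ are CM characters as in \eqref{E:twist}. For $\eta\in\{1,\chi\chi'\}$ put
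\[\sU_\Psi(\eta)=\prod_{\phi\in\Psi}\sU(K,\phi\eta).\]
This is defined, since $\sD(K,\phi\eta)$ divides $\sD(F_1,\xi_1\eta)\neq0$. By \eqref{E:mobius}, \eqref{E:artinL} and \eqref{E:artinD},
\[\sU_\Psi(\eta)\sim x^{t}\prod_m\sU(F_m,\xi_m\eta)^{\boldsymbol\mu(m)}\]
with an integer $t$ that does not depend on $\eta$. Proposition \ref{P:nu} gives $\nu(\sU_\Psi(1))=1$. This is the asserted equality with $b=\ord_x\sU_\Psi(1)$. Moreover $\sU_\Psi(\chi\chi')\sim\sU_\Psi(1)$ by \eqref{E:twist}, so
\[b=\ord_x\sU_\Psi(\chi\chi').\]

It remains to choose $\chi'$ suitably. Let $\varkappa$ be a character of order $p$ of the cyclotomic $\Z_p$-extension of $K$. The cuspidal representation attached to $E/K$ twisted by $\psi\chi\varkappa$ is not self-dual, since $E$ has no complex multiplication and $(\psi\chi\varkappa)^2\neq1$. By Theorem \ref{T:FH} we can choose $\chi'$ with $L(E/K,\psi\chi\chi'\varkappa,1)\neq0$. By Shimura's algebraicity theorem \cite{Shi}, the same holds for every Galois conjugate of $\psi\chi\chi'\varkappa$. Hence $\sL(K,\phi\chi\chi')(2,s)\not\equiv0$ for all $\phi\in\Psi$. So the numerator of $\sU_\Psi(\chi\chi')$ is not divisible by $x$, and $b\leq0$.
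\end{proof}

\section{Non-vanishing of Stark--Heegner points}

\subsection{The main theorem}
The localization at $p$ of a class in $\Sel(K,\phi)$ lies in $E(K_p)\mathbin{\widehat\ot}\Qbar_p$, so $\lambda$ is defined on $\Sel(K,\phi)$. Note that $\Psi$ is stable under $\phi\mapsto\phi^{-1}$, and that $\Sel(K,\phi^{-1})$ is the $\phi$-part of the pro-$p$ Selmer group of $E$ over $H$.

\begin{thm}\label{T:main}
Suppose that, for every $\phi\in\Psi$, the space $\Sel(K,\phi)$ has dimension one and $\lambda$ is non-zero on it. Then, for every $\phi\in\Psi$, the function $\cL_\phi(k)$ has a simple zero at $k=2$ and $\lambda(P_\phi)\neq0$.

Let $\mathbf P_\phi\in\Sel(K,\phi^{-1})$ be the class with $\lambda(\mathbf P_\phi)=\lambda(P_\phi)$. Then each $L_p(E/K,\phi,s)$ vanishes to order at least two at $s=1$, and the formula of Theorem B holds.
\end{thm}

\begin{proof}
By Proposition \ref{P:lead}(2) and Theorem \ref{T:orbit}, the leading form of $\prod_\phi\sL(K,\phi)$ is
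\[C_0\,x^b\prod_{\phi\in\Psi}\Delta_\phi(x,y)\qquad\text{with }C_0\neq0,\ b\leq0,\ \Delta_\phi(1,0)\neq0.\]
This form has degree $2\#\Psi+b$ and does not vanish on the line $y=0$. So the restriction of $\prod_\phi\sL(K,\phi)$ to this line vanishes to order exactly $2\#\Psi+b$. By \eqref{E:sqrt} the restriction is a unit times $\prod_\phi\cL_\phi(k)^2$, and every $\cL_\phi$ vanishes at $k=2$ by \eqref{E:BD}. Since $b\leq0$, we conclude that $b=0$ and that every $\cL_\phi$ has a simple zero. By \eqref{E:BD}, $\lambda(P_\phi)\neq0$.

The leading form of each $\sL(K,\phi)$ is non-zero on $y=0$, so it has degree two. Hence $L_p(E/K,\phi,s)$ vanishes to order at least two. The classes $\mathbf P_\phi$ are non-zero, and we may use them as the bases in Proposition \ref{P:lead}(2). Evaluating the leading form at $(x,y)=(1,0)$ and using \eqref{E:sqrt} and \eqref{E:BD}, we get
\[C_0\prod_\phi\lambda(\mathbf P_\phi)^2\in\Qbar^\times\cdot\prod_\phi\lambda(P_\phi)^2.\]
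Thus $C_0\in\Qbar^\times$. Evaluating at $(x,y)=(0,1)$, we get
\[\prod_\phi\tfrac12L_p''(E/K,\phi,1)=\pm C_0\prod_\phi2\log_pq_E\cdot\langle\mathbf P_\phi,\mathbf P_{\phi^{-1}}\rangle_p,\]
which is the required formula.
\end{proof}

\subsection{Proof of Theorems A and B}
The representation $E(H)\ot\Q$ of $\Gal(H/K)$ is rational, so $\dim E(H)^\phi=1$ for every $\phi\in\Psi$. Since $\Sha(E/H)[p^\infty]$ is finite, we have
\[\Sel(K,\phi^{-1})=E(H)^\phi\ot_{\Qbar}\Qbar_p.\]
Both theorems now follow from Theorem \ref{T:main} and the lemma below.

\begin{lm}
Let $\phi\in\Psi$ and let $Q\in E(H)^\phi$ be non-zero. Then $\lambda(Q)\neq0$.
\end{lm}

\begin{proof}
Let $\sigma\in\Gal(H/\Q)$ be the Frobenius element at the prime given by our embedding, and let $a_p=\pm1$ be the $p$-th coefficient of $E$. The Galois equivariance of the Tate uniformization gives $\lambda(Q)=\log_E(Q+a_p\sigma Q)$. The element $\sigma$ is a reflection in the dihedral group $\Gal(H/\Q)$, so $\sigma Q\in E(H)^{\phi^{-1}}$. Since $\phi\neq\phi^{-1}$, we have $Q+a_p\sigma Q\neq0$ in $E(H)\ot\Qbar$.

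The curve $E$ has no complex multiplication. By the $p$-adic analytic subgroup theorem \cite{FP} applied to the powers of $E$, the $p$-adic logarithms of $\Z$-linearly independent points of $E(H)$ are linearly independent over $\Qbar$. So $\log_E$ is injective on $E(H)\ot\Qbar$.
\end{proof}

\begin{thebibliography}{BDGP96}

\bibitem[BJPV25]{BJPV} M. Bansal, S. Jha, A. Pal and G. Venkat, \emph{A $p$-converse theorem for real quadratic fields}, arXiv:2504.21799.

\bibitem[BDGP96]{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996).

\bibitem[BDJ22]{BDJ} D. Barrera, M. Dimitrov and A. Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem[BD05]{BD05} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).

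\bibitem[BD09]{BD09} M. Bertolini and H. Darmon, \emph{The rationality of Stark--Heegner points over genus fields of real quadratic fields}, Ann. of Math. 170 (2009).

\bibitem[BSV22]{BSV} M. Bertolini, M. A. Seveso and R. Venerucci, \emph{Balanced diagonal classes and rational points on elliptic curves}, Ast\'erisque 434 (2022).

\bibitem[BCS24]{BCS} A. Burungale, F. Castella and C. Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, arXiv:2405.00270.

\bibitem[Car94]{Car} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

\bibitem[CG96]{CG} J. Coates and R. Greenberg, \emph{Kummer theory for abelian varieties over local fields}, Invent. Math. 124 (1996).

\bibitem[CV07]{CV} C. Cornut and V. Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, London Math. Soc. Lecture Note Ser. 320 (2007).

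\bibitem[Dar01]{Dar} H. Darmon, \emph{Integration on $\mathcal H_p\times\mathcal H$ and arithmetic applications}, Ann. of Math. 154 (2001).

\bibitem[DPV21]{DPV} H. Darmon, A. Pozzi and J. Vonk, \emph{Diagonal restrictions of $p$-adic Eisenstein families}, Math. Ann. 379 (2021).

\bibitem[DR22]{DR} H. Darmon and V. Rotger, \emph{Stark--Heegner points and diagonal classes}, Ast\'erisque 434 (2022).

\bibitem[Dis17]{Dis17} D. Disegni, \emph{The $p$-adic Gross--Zagier formula on Shimura curves}, Compos. Math. 153 (2017).

\bibitem[Dis23]{Dis23} D. Disegni, \emph{$p$-adic $L$-functions via local-global interpolation: the case of $\GL_2\times\mathrm{GU}(1)$}, Canad. J. Math. 75 (2023).

\bibitem[FH95]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. 142 (1995).

\bibitem[FP15]{FP} C. Fuchs and D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).

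\bibitem[GS93]{GS} R. Greenberg and G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem[Hid91]{Hida} H. Hida, \emph{On $p$-adic $L$-functions of $\GL(2)\times\GL(2)$ over totally real fields}, Ann. Inst. Fourier 41 (1991).

\bibitem[How06]{How} B. Howard, \emph{Bipartite Euler systems}, J. Reine Angew. Math. 597 (2006).

\bibitem[HY20]{HY} M.-L. Hsieh and S. Yamana, \emph{Restriction of Eisenstein series and Stark--Heegner points}, arXiv preprint (2020).

\bibitem[Hun17]{Hung} P.-C. Hung, \emph{On the non-vanishing mod $\ell$ of central $L$-values with anticyclotomic twists for Hilbert modular forms}, J. Number Theory 173 (2017).

\bibitem[Lon12]{Lon} M. Longo, \emph{Anticyclotomic Iwasawa's main conjecture for Hilbert modular forms}, Comment. Math. Helv. 87 (2012).

\bibitem[LMH20]{LMH} M. Longo, K. Martin and Y. Hu, \emph{Rationality of Darmon points over genus fields of non-maximal orders}, Ann. Math. Qu\'e. 44 (2020).

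\bibitem[Maz78]{Maz} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978).

\bibitem[Mok09]{Mok} C. P. Mok, \emph{The exceptional zero conjecture for Hilbert modular forms}, Compos. Math. 145 (2009).

\bibitem[Nek06]{Nek06} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[Nek12]{Nek12} J. Nekov\'a\v r, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. 64 (2012).

\bibitem[Rib90]{Rib} K. Ribet, \emph{On modular representations of $\Gal(\Qbar/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).

\bibitem[Roh84]{Roh} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[Shi78]{Shi} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).

\bibitem[Spi14]{Spi} M. Spie\ss, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).

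\bibitem[Swe20]{Swe} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Ven16]{Ven} R. Venerucci, \emph{On the $p$-converse of the Kolyvagin--Gross--Zagier theorem}, Comment. Math. Helv. 91 (2016).

\bibitem[Wan15]{Wan} X. Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma 3 (2015), e18.

\bibitem[Xie19]{Xie} B. Xie, \emph{Iwasawa theory of Hilbert modular forms for anticyclotomic extensions}, arXiv:1909.10162.

\bibitem[Zha01]{Zha} S. Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. 153 (2001).

\end{thebibliography}
\end{document}
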